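\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sn}{\mathcal{S}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\vX}{\mathsf{X}}
\newcommand{\vY}{\mathsf{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\phin}{\phi^{\mathrm{in}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger maps into almost Hermitian manifolds]
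{Global Schr\"odinger maps into almost Hermitian manifolds: small critical data without the K\"ahler condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger map equation from $\R^d$ into a compact almost Hermitian manifold whose almost complex structure need not be parallel. We show that smooth data which are small in $\dot H^{d/2}$ give global smooth solutions, and that these solutions scatter. For $d\geq3$ the target is arbitrary. For $d=2$ it is assumed to be quasi-K\"ahler, a class which contains the six-sphere and every compact symplectic manifold with a compatible metric. Each norm $\dot H^\sigma$, $\sigma\geq d/2$, stays below a multiple of its initial value, and the smallness threshold does not depend on $\sigma$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\M,g,J)$ be a compact almost Hermitian manifold of real dimension $2n$, so that $J^2=-1$ and $J$ preserves $g$. We embed $\M$ isometrically in $\R^D$, write $\Pi(p)$ for the orthogonal projection onto $T_p\M$, and set $\J(p)=J(p)\Pi(p)$. The subject of this paper is the initial-value problem
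\begin{equation}\label{eq}
\begin{cases}
\partial_t\phi=\J(\phi)\Delta\phi\quad\text{on }\R\times\R^d,\\
\phi(0)=\phin,
\end{cases}
\end{equation}
for maps $\phi:\R\times\R^d\to\M$, $d\geq2$. Since $\Pi(\phi)\Delta\phi$ is the tension field of $\phi$, this is the Schr\"odinger map equation. For $\M=\mathbb S^2$ and $\M=\mathbb S^6$ it reads $\partial_t\phi=\phi\times\Delta\phi$, with the cross product of $\R^3$ or $\R^7$. When the form $g(J\cdot,\cdot)$ is closed, it is the Hamiltonian flow of the Dirichlet energy for maps into a symplectic manifold \cite{DW}.

The manifold $\M$ is K\"ahler if $\nabla J=0$. It is \emph{quasi-K\"ahler} if
\begin{equation}\label{qk}
\nabla_{J\vX}J=-J\,\nabla_{\vX}J\qquad\text{for every tangent vector }\vX.
\end{equation}
Almost K\"ahler manifolds, that is, symplectic manifolds with a compatible metric, satisfy \eqref{qk}. So do nearly K\"ahler manifolds such as $\mathbb S^6$; see \cite{GH}. For $Q\in\M$ let $H^\infty_Q$ be the set of maps $f:\R^d\to\M$ such that $f-Q\in H^\sigma$ for all $\sigma\geq0$.

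\begin{theorem}[Global regularity]\label{thm1}
Assume that $d\geq3$, or that $d=2$ and $\M$ is quasi-K\"ahler. There is $\eps_0=\eps_0(d,\M)>0$ with the following property. If $Q\in\M$, $\phin\in H^\infty_Q$ and $\|\phin-Q\|_{\dot H^{d/2}}\leq\eps_0$, then \eqref{eq} has a unique solution $\phi\in C(\R:H^\infty_Q)$, and
\[
\sup_{t\in\R}\|\phi(t)-Q\|_{\dot H^{d/2}}\leq C\|\phin-Q\|_{\dot H^{d/2}}.
\]
\end{theorem}

\begin{theorem}[Uniform bounds and scattering]\label{thm2}
Under the same assumptions, with the same $\eps_0$,
\begin{equation}\label{unif}
\sup_{t\in\R}\|\phi(t)-Q\|_{\dot H^{\sigma}}\leq C_\sigma\|\phin-Q\|_{\dot H^{\sigma}}\qquad\text{for every }\sigma\geq d/2.
\end{equation}
Moreover, there are functions $f_\pm:\R^d\to T_Q\M$ such that, for every $\sigma\geq d/2$,
\[
\|\phi(t)-Q\|_{L^\infty}+\|\phi(t)-Q-e^{t\J(Q)\Delta}f_\pm\|_{\dot H^\sigma}\to0\qquad\text{as }t\to\pm\infty.
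\]
\end{theorem}

For $\M=\mathbb S^2$, Theorem \ref{thm1} is the main theorem of Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. It followed results in the critical Besov spaces for $d\geq3$ \cite{IK,Be1} and in $\dot H^{d/2}$ for $d\geq4$ \cite{BIK}. In \cite{BIKT} the uniform bounds up to order $\sigma_1$ require a threshold which depends on $\sigma_1$; Theorem \ref{thm2} removes this dependence. Li \cite{Li1,Li2} extended the small data theory to all compact K\"ahler targets. In another direction, Smith \cite{Sm}, Dodson \cite{Do} and Dodson and Marzuola \cite{DM} replaced the smallness of the Sobolev norm by that of a Besov norm, again for K\"ahler targets. Without the K\"ahler condition, Chihara \cite{Ch} proved short-time existence on closed domains at high regularity. We know of no earlier global theorem at critical regularity for non-K\"ahler targets in dimensions $d\geq2$.

The K\"ahler condition makes the nonlinearity cubic. In general, in normal coordinates $z\in\C^n$, equation \eqref{eq} has the schematic form
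\begin{equation}\label{model}
(\partial_t-i\Delta)z=\bar z\,\Delta\bar z+z\,\Delta\bar z+\text{cubic terms},
\end{equation}
where the coefficients of the quadratic terms are the components of $\nabla J$. These terms cause two difficulties.

The first is that they lose derivatives, and that in low dimensions Strichartz estimates cannot control quadratic terms at all. We remove the first term of \eqref{model}, and the low--high part of the second, by a normal form in the sense of Shatah \cite{Sh}. For low--high interactions this is the mechanism used in \cite{Ch}. A map which is small in $\dot H^{d/2}$ need not stay in one chart, so the coefficients of the normal form must vary with the point and with the frequency. We evaluate them in a frame which is transported in the Littlewood--Paley parameter. This frame replaces the caloric gauge used in \cite{BIKT}, and is a geometric version of the wave map gauges of Tao \cite{Ta1} and of Sterbenz and Tataru \cite{ST}.

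The second difficulty is that $z\Delta\bar z$ is resonant when the three frequencies form a right triangle. This term is absent exactly when \eqref{qk} holds. For $d\geq3$ we control it by a trilinear estimate in the space $V^2$. Hirayama \cite{Hi} used such spaces for semilinear quadratic systems. For $d=3$ one needs a trilinear restriction estimate below $L^1$. Such estimates are due to Bejenaru \cite{Be2}, and were applied to a quadratic equation in three dimensions by Bejenaru, Borges and Chan \cite{BBC}. We need to track the ratio of the frequencies, so we include a proof of the version that we use.

The cubic terms are handled by bilinear estimates of interaction Morawetz type. These go back to Planchon and Vega \cite{PV} and were used for Schr\"odinger maps in \cite{Sm,Do,DM}. The translation invariant formulation with a source term follows Ifrim and Tataru \cite{IT}.

We leave open the case in which $d=2$ and \eqref{qk} fails. There the trilinear restriction estimate would be needed at its endpoint, and our argument has no room. We also do not discuss the extension of the flow to rough data.

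\section{The gauge and the normal form}\label{setup}

Fix a radial $\chi\in C_c^\infty(\R^d)$ which equals $1$ for $|\xi|\leq1$ and vanishes for $|\xi|\geq2$, and let $\chi_0(\xi)=\chi(\xi)-\chi(2\xi)$. For $h\in\R$ and $k\in\Z$ let $P_{\leq h}$ and $P_k$ be the multipliers with symbols $\chi(2^{-h}\xi)$ and $\chi_0(2^{-k}\xi)$. We write
\[
\widetilde P_k=P_{k-1}+P_k+P_{k+1},\quad \phi_{\leq h}=P_{\leq h}\phi,\quad\phi_k=P_k\phi,\quad f^y(t,x)=f(t,x+y),\quad L=\partial_t-i\Delta.
\]
A function \emph{has frequency} $\lambda$ if its spatial Fourier transform is supported in $\{\lambda/4\leq|\xi|\leq4\lambda\}$. Repeated spatial indices $a,b$ are summed.

Let $\pi:\R^D\to\R^D$ be smooth, compactly supported, and equal to the nearest point projection near $\M$. Extend $\J$ to a smooth, compactly supported, skew-symmetric matrix function with $\J=\J\circ\pi$ near $\M$.

\subsection{The frame}
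A unitary frame at $p\in\M$ is a real-linear isometry $\e:\C^n\to T_p\M\subset\R^D$ with $J\e z=\e(iz)$. Its real adjoint satisfies $\e\e^*=\Pi$ and $\e^*\J=i\e^*$.

The tensor $\nabla_\vX J$ is skew and anticommutes with $J$. Hence the connection $\widetilde\nabla=\nabla-\frac12J\nabla J$ preserves both $g$ and $J$. Along a map $p$ it is given by $\widetilde\nabla_\mu=\partial_\mu-\Gamma(p,\partial_\mu p)$, where
\[
\Gamma(p,\vX)\vY=\mathrm{II}(\Pi\vX,\Pi\vY)+\tfrac12J(\nabla_{\Pi\vX}J)\Pi\vY
\]
and $\mathrm{II}$ is the second fundamental form. We denote its curvature by $\widetilde R$.

Let $\phi\in C([0,T]:H^\infty_Q)$ solve \eqref{eq}, and assume that $\phi-Q$ is small in $L^\infty_t\dot H^{d/2}$. By the Poincar\'e and Sobolev inequalities,
\[
\operatorname{dist}(\phi_{\leq h},\M)\lesssim\|\nabla\phi\|_{L^\infty_tL^d_x}\ll1,
\]
so $p_h=\pi(\phi_{\leq h})$ takes values in $\M$. Fix a unitary frame $\e_Q$ at $Q$, and define unitary frames $\e_h(t,x)$ at $p_h(t,x)$ by parallel transport in $h$:
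\begin{equation}\label{frame}
\partial_h\e_h=\Gamma(p_h,\partial_hp_h)\e_h,\qquad \e_{-\infty}=\e_Q.
\end{equation}
As $h\to-\infty$, the function $\partial_h\phi_{\leq h}$ and all its derivatives in $(t,x)$ are $O_\phi(2^{dh/2})$. Thus $\e_h$ is well defined and smooth. For $\partial_\mu\in\{\partial_t,\partial_1,\dots,\partial_d\}$, the coefficient $A_\mu=\e^*\widetilde\nabla_\mu\e$ satisfies
\begin{equation}\label{conn}
\partial_\mu\e_h=\Gamma(p_h,\partial_\mu p_h)\e_h+\e_hA_\mu(h),\qquad
A_\mu(h)=\int_{-\infty}^h\e_s^*\widetilde R(\partial_sp_s,\partial_\mu p_s)\e_s\,ds.
\end{equation}

At the unit scale we abbreviate $\ell=\phi_{\leq0}$, $p=p_0$, $\e=\e_0$, and all tensors are evaluated at $p$. For $\vX,\vY\in\R^D$ set
\[
B(\vX,\vY)=\e^*(\nabla_{\Pi\vX}J)\Pi\vY,\qquad B_\pm(\vX,\vY)=\tfrac12\big(B(\vX,\vY)\mp iB(\J\vX,\vY)\big).
\]
We extend these to complex-linear maps $\C^D\otimes\C^D\to\C^n$. Then $B=B_++B_-$ and
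\begin{equation}\label{types}
B_\pm(\J\vX,\vY)=\pm iB_\pm(\vX,\vY),\qquad B_\pm(\vX,\J\vY)=-iB_\pm(\vX,\vY).
\end{equation}
If \eqref{qk} holds then $B_+=0$. The definition of $\nabla J$ and the skew-symmetry of $J\nabla J$ give
\begin{equation}\label{ids}
\e^*\big(\J'(p)\vX\big)\Pi\vY=B(\vX,\vY),\qquad \big(\Gamma(p,\vX)\e\big)^*\Pi\vY=-\tfrac i2B(\vX,\vY).
\end{equation}

\subsection{The normal form}
A \emph{symbol of order $r$} is a smooth function $m(\xi,\eta)$, supported where $|\xi+\eta|\leq4$ and $|\xi|+|\eta|\geq1/2$, such that
\[
|\partial_\xi^\alpha\partial_\zeta^\beta[m(\xi,\zeta-\xi)]|\lesssim_{\alpha,\beta}\langle\xi\rangle^{r-|\alpha|}.
\]
Let $\T_m(f,g)$ be the bilinear operator which multiplies $\hat f(\xi)\otimes\hat g(\eta)$ by $m(\xi,\eta)$. The support condition gives
\begin{equation}\label{dec}
\T_m(f,g)=\sum_{|j|\leq4}\big[\T_m(P_{\leq-5}f,P_jg)+\T_m(P_jf,P_{\leq-5}g)\big]+\sum_{\substack{j,l\geq-4\\|j-l|\leq10}}\T_m(P_jf,P_lg).
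\end{equation}
If $F$ and $F'$ are the two projected inputs of a term in \eqref{dec}, that term has the form
\begin{equation}\label{ker}
\iint\KK(y,z)\,F^y\otimes(F')^z\,dy\,dz,\qquad\iint|\KK(y,z)|(1+|y|+|z|)\,dy\,dz\lesssim2^{rj}.
\end{equation}
For a matrix of symbols we write $\T_m(\nabla f,\nabla g)=\T_{m_{ab}}(\partial_af,\partial_bg)$.

The symbol $\chi_0(\xi+\eta)-\chi(\xi)\chi_0(\eta)$ vanishes at $\xi=0$, so it equals $\xi_a\nu_a$ for some symbols $\nu_a$ of order $-1$. The symbols $\kappa_{ab}=\nu_a\eta_b$ have order $0$, and
\begin{equation}\label{comm}
P_0(f\otimes\Delta g)-P_{\leq0}f\otimes\Delta P_0g=\T_\kappa(\nabla f,\nabla g).
\end{equation}
We show in Lemma \ref{first} that the quadratic part of $L(\e^*\phi_0)$ is
\begin{equation}\label{quad}
\QQ=B\,\T_\kappa(\nabla\phi,\nabla\phi)-B(\partial_a\ell,\partial_a\phi_0)-B_-(\Delta\ell,\phi_0)=\sum_\pm B_\pm\T_{m^\pm}(\nabla\phi,\nabla\phi),
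\end{equation}
where
\[
m^+_{ab}=\kappa_{ab}-\chi(\xi)\chi_0(\eta)\delta_{ab},\qquad m^-_{ab}=m^+_{ab}-\chi(\xi)\chi_0(\eta)\,\xi_a\eta_b|\eta|^{-2}.
\]
The two resonance functions are $\Omega_\pm=|\xi+\eta|^2+|\eta|^2\mp|\xi|^2$. The function $\Omega_-$ is elliptic. On the support of a symbol, $\Omega_+=2\eta\cdot(\xi+\eta)$ is bounded below when $|\xi|\leq1/16$. Therefore
\[
q^-=im^-/\Omega_-,\qquad q^+=i\chi(32\xi)m^+/\Omega_+
\]
have order $-2$. We define
\begin{equation}\label{vdef}
\Lambda=\sum_\pm B_\pm\T_{q^\pm}(\nabla\phi,\nabla\phi),\qquad v_0=\widetilde P_0(\e^*\phi_0+\Lambda).
\end{equation}
The part of $\QQ$ which $\Lambda$ does not cancel is
\[
\QQ_{\rm res}=B_+\T_{(1-\chi(32\xi))m^+}(\nabla\phi,\nabla\phi).
\]
For $k\in\Z$ we define $v_k$ by scaling: $v_k(4^{-k}t,2^{-k}x)$ is the function $v_0$ built from the solution $\phi(4^{-k}t,2^{-k}x)$. The function $v_k$ has frequency $2^k$. The functions $v_k$ are our dynamical variables, and we set
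\[
\rho_k=\phi_k-\e_kv_k .
\]

\section{Function spaces}\label{spaces}

All space-time norms are taken on $\R\times\R^d$. A function given on $[0,T]$ is extended by zero unless we say otherwise. Let
\[
S=L^\infty_tL^2_x\cap L^4_tL^{2d/(d-1)}_x,\qquad G=L^4_tL^{2d}_x .
\]
Thus $S$ is a Strichartz space, and the $G$ norm of $\nabla\phi$ is scale invariant.

Let $\mathcal W_k$ be the set of $f\in C(\R:L^2)$ with Fourier support in $\{|\xi|\leq2^{k+5}\}$ and with $Lf\in L^1_tL^2_x$. For such $f$ the quantity
\[
[f]=\Big(\|f\|_S^2+\sup_{y\in\R^d}\big\||f^y|\,|Lf|\big\|_{L^1_{t,x}}\Big)^{1/2}
\]
is finite. The spaces $Z$ and $Y$ below play the roles of the local smoothing and maximal function spaces of \cite{BIKT}.

\begin{definition}
We set
\begin{align*}
\|g\|_Z&=\sup\{\|fg\|_{L^2_{t,x}}:\ k\in\Z,\ f\in\mathcal W_k,\ [f]\leq2^{-k(d-1)/2}\},\\
\|f\|_Y&=\sup\{\|fg\|_{L^2_{t,x}}:\ \|g\|_Z\leq1\},\\
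\|f\|_{X_k}&=\|f\|_S+2^{k/2}\|f\|_Z+2^{-k(d-1)/2}\|f\|_Y,\\
\|F\|_{N_k}&=\sup\{\|Fg\|_{L^1_{t,x}}:\ \|g\|_{X_k}\leq1\}.
\end{align*}
At the unit scale we also use the multiplier norms
\[
\|f\|_M=\sup_{\|g\|_{X_0}\leq1}\|fg\|_{L^2_{t,x}},\qquad\|f\|_{M^2}=\sup_{\|g\|_{X_0}\leq1}\|fg\|_{N_0}.
\]
\end{definition}

We call a norm \emph{admissible} if it is monotone in $|f|$, invariant under translations in $x$, and satisfies Minkowski's integral inequality. All the norms above are admissible. H\"older's inequality and the definitions give
\begin{equation}\label{holder}
\begin{gathered}
\|fg\|_{L^2}\leq\|f\|_G\|g\|_S,\qquad\|f\|_M\leq\min\{\|f\|_G,\|f\|_Y,\|f\|_Z\},\\
\|fg\|_{N_0}\leq\min\{\|f\|_M\|g\|_{L^2},\ \|f\|_{M^2}\|g\|_{X_0}\},\qquad\|fg\|_{M^2}\leq\|f\|_M\|g\|_M.
\end{gathered}
\end{equation}

For the resonant term we need the space $V=V^2_\Delta$. It consists of right-continuous functions $f:\R\to L^2$, with norm
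\[
\|f\|_V=\|f\|_{L^\infty_tL^2_x}+\sup_{t_0<\dots<t_N}\Big(\sum_j\|e^{-it_{j+1}\Delta}f(t_{j+1})-e^{-it_j\Delta}f(t_j)\|_{L^2}^2\Big)^{1/2}.
\]
For $F\in L^1_tL^2_x$ let
\[
\|F\|_{V'}=\sup_{\|w\|_V\leq1}\Big|\iint F\cdot\bar w\Big|,\qquad \|F\|_{\NN_k}=\inf_{F=F_1+F_2}\big(\|F_1\|_{N_k}+\|F_2\|_{V'}\big),
\]
where $F_1,F_2\in L^1_tL^2_x$. Note that $\|F\|_{\NN_k}\leq\|F\|_{L^1_tL^2_x}$.

An \emph{atom} is a finite sum $\sum_j1_{I_j}(t)e^{it\Delta}f_j$, with disjoint intervals $I_j$ and $\sum\|f_j\|_{L^2}^2\leq1$. We use three standard facts, for which see \cite[Section 2]{HHK}.
\begin{itemize}
\item[(V1)] If $F\in L^1_tL^2_x$, then $\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds$ is a series of atoms whose coefficients have $\ell^1$ norm $\lesssim\|F\|_{V'}$. Atoms are bounded in $V$.
\item[(V2)] If $\|f\|_V\leq1$, then $f=C\sum_{N\geq0}f^{(N)}$, where the $f^{(N)}$ are atoms with $\|f^{(N)}\|_{L^\infty_tL^2_x}\leq2^{-N}$. Also $V\subset S$.
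\item[(V3)] A smooth Fourier cutoff to $\{|\tau+|\xi|^2|\lesssim\lambda\}$ is bounded on $V$. The complementary cutoff maps $V$ to $L^2_{t,x}$ with norm $\lesssim\lambda^{-1/2}$.
\end{itemize}

The next two propositions are proved in Sections \ref{linear} and \ref{tri}.

\begin{proposition}[Main linear estimate]\label{lin}
If $v\in\mathcal W_k$ has frequency $2^k$, then
\[
\|v\|_{X_k}+\|v\|_V\lesssim\|v(0)\|_{L^2}+\|Lv\|_{\NN_k}.
\]
\end{proposition}

\begin{proposition}[Trilinear estimate]\label{trilin}
Let $d\geq3$. There are $\delta_0,\vartheta>0$ such that the following holds for all $\lambda\geq1$. Let $f,g,w\in V$, where $g$ has frequency $1$, $w$ has frequency $\lambda$, and one of the three has compact support in time. Let $b\in L^\infty$ have space-time Fourier support in $\{|\xi|\leq\vartheta,\ |\tau|\leq\vartheta\lambda\}$. Then
\[
\Big|\iint b\,f\,\bar g\,\bar w\,dx\,dt\Big|\lesssim\lambda^{-\delta_0}\|b\|_{L^\infty}\|f\|_V\|g\|_V\|w\|_V.
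\]
\end{proposition}

\section{Outline of the proof}\label{outline}

Reversing time amounts to replacing $J$ by $-J$, which preserves \eqref{qk}. So we only consider $t\geq0$. The following local result is proved in Section \ref{local}.

\begin{proposition}[Smooth solutions]\label{lwp}
For $\phin\in H^\infty_Q$, problem \eqref{eq} has a unique maximal solution $\phi\in C([0,T_*):H^\infty_Q)$. If $T_*<\infty$, then $\|\nabla\phi(t)\|_{W^{1,\infty}}$ is unbounded on $[0,T_*)$.
\end{proposition}

For a solution on $[0,T]$ as in Section \ref{setup}, define
\begin{gather*}
a_k=\|1_{[0,T]}\phi_k\|_{X_k}+\|v_k(0)\|_{L^2}+\|1_{[0,T]}Lv_k\|_{\NN_k},\\
\Sn_\sigma=\Sn_\sigma(T)=\Big(\sum_k2^{2\sigma k}a_k^2\Big)^{1/2},\qquad c_k=\sup_j2^{-\delta|k-j|}2^{dj/2}a_j.
\end{gather*}
Here $\delta=1/8$ if $d=2$, and $\delta=\min\{1/8,\delta_0/2\}$ if $d\geq3$. The frequency envelope $c_k$ satisfies $c_j\leq2^{\delta|j-k|}c_k$ and $\|c\|_{\ell^2}\lesssim\Sn_{d/2}$. We continue $v_k$ outside $[0,T]$ as a free wave. Proposition \ref{lin} then gives
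\begin{equation}\label{vk}
\|v_k\|_{X_k}+\|v_k\|_V\lesssim a_k.
\end{equation}

\begin{proposition}[Bootstrap estimate]\label{boot}
Let $d$ and $\M$ be as in Theorem \ref{thm1}. There is $\eps=\eps(d,\M)>0$ such that, if $\Sn_{d/2}\leq\eps$, then
\begin{equation}\label{main}
a_k\leq C\|P_k\phin\|_{L^2}+C_\sigma c_k2^{-\sigma k}\Sn_\sigma\qquad\text{for all }k\in\Z,\ \sigma\geq d/2.
\end{equation}
\end{proposition}

Sections \ref{bounds} and \ref{pert} contain the proof of this proposition. We first deduce the theorems from it.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $\gamma=\|\phin-Q\|_{\dot H^{d/2}}\leq\eps_0$, and fix $T_1<T_*$. On any interval $[0,T]\subset[0,T_1]$ where the smallness assumption of Section \ref{setup} holds, the smoothness of $\phi$ and \eqref{frame}, \eqref{conn}, \eqref{dec}, \eqref{ker} give
\[
\|(\phi_k,v_k,L\phi_k,Lv_k)\|_{L^\infty_tL^2_x}\lesssim_{\phi,T_1,K}\min\{1,2^{-Kk}\}\qquad\text{for every }K.
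\]
By Proposition \ref{lin}, all the $\Sn_\sigma(T)$ are therefore finite. By \eqref{dec} and \eqref{ker} we also have $\|v_k(0)\|_{L^2}\lesssim\sum_{j\geq k-4}\|P_j\phin\|_{L^2}$. Now apply Proposition \ref{lin} to $\phi_k$ on a short interval, placing $L\phi_k$ in $L^1_tL^2_x$. This gives
\[
\Sn_{d/2}(s)\leq C\gamma+C_{\phi,T_1}s,\qquad\Sn_{d/2}(T+s)\leq C\Sn_{d/2}(T)+C_{\phi,T_1}s.
\]
In particular the smallness assumption persists as long as the right-hand sides are small.

After decreasing $\eps$, \eqref{main} with $\sigma=d/2$ shows that $\Sn_{d/2}\leq\eps$ implies $\Sn_{d/2}\leq C\gamma$. If $\eps_0\ll\eps$, induction in steps of a fixed length $s$ yields $\Sn_{d/2}(T)\leq C\gamma$ for all $T\leq T_1$, hence for all $T<T_*$. Using \eqref{main} again,
\begin{equation}\label{env}
c_k\lesssim\gamma_k:=\sup_j2^{-\delta|k-j|}2^{dj/2}\|P_j\phin\|_{L^2}.
\end{equation}

Let $\sigma>d/2$. We may assume $\phin\not\equiv Q$, and rescale so that $\|\phin-Q\|_{\dot H^\sigma}=1$. Then $\gamma_k\lesssim_\sigma2^{-k\min\{\delta,\sigma-d/2\}}$ for $k\geq0$. So there is $k_0=k_0(\sigma)$ with $C_\sigma(\sum_{k>k_0}c_k^2)^{1/2}\leq1/2$. Using \eqref{main} only for $k>k_0$, we obtain
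\[
\Sn_\sigma\leq2^{(\sigma-d/2)k_0}\Sn_{d/2}+C'_\sigma+\tfrac12\Sn_\sigma .
\]
This proves \eqref{unif} on $[0,T_*)$. By Proposition \ref{lwp}, $T_*=\infty$.

It remains to prove scattering. Each $\phi_k$ belongs to $L^4_tL^\infty_x$ and is Lipschitz in $t$ with values in $L^\infty_x$. Hence $\|\phi_k(t)\|_{L^\infty}\to0$. Since $\phin\in H_Q^\infty$, the sequence $\gamma_k$ is summable, and \eqref{env} gives $\sum_k\|\phi_k(t)\|_{L^\infty}\to0$. So $\phi(t)\to Q$ uniformly. By \eqref{frame} and \eqref{conn}, also $\e_k(t)\to\e_Q$ and $\nabla\e_k(t)\to0$ uniformly in $x$. Lemma \ref{recon} below, applied at a fixed time with $(\cA,\cB,\cC)=(L^\infty_x,L^2_x,L^2_x)$, shows that $\|\rho_k(t)\|_{L^2}\to0$.

The bound \eqref{vk} is uniform in $T$, so $e^{-it\Delta}v_k(t)$ has a limit $f_k$ in $L^2$. Therefore $\|\phi_k(t)-\e_Qe^{it\Delta}f_k\|_{L^2}\to0$ for each $k$. We take $f_+=\e_Q\sum_kf_k$ and sum over $k$ by dominated convergence.
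\end{proof}

\section{Bounds on the map and on the frame}\label{bounds}

In this section and the next we assume $\Sn_{d/2}\leq\eps$, fix $\sigma\geq d/2$, and write $\Sn=\Sn_\sigma$. Constants may depend on $\sigma$ only in bounds which contain $\Sn$.

The Bernstein, Littlewood--Paley and Sobolev inequalities give
\begin{equation}\label{basic}
\begin{gathered}
\|\phi_j\|_{L^\infty}+2^j\|\phi_j\|_G+2^{j/2}\|\phi_j\|_Y+2^{(d+1)j/2}\|\phi_j\|_Z\lesssim c_j,\qquad\|\phi_j\|_S\leq2^{-\sigma j}\Sn,\\
\|\nabla\phi\|_G+\|\nabla\phi\|_{L^\infty_tL^d_x}\lesssim\eps.
\end{gathered}
\end{equation}
By \eqref{vk}, the first line also holds for $v_j$, up to constants. Using $Y$ for $j\leq0$ and $Z$ for $j>0$, we find
\begin{equation}\label{Mb}
\|\nabla\phi_j\|_M\lesssim2^{-|j|/2}c_j,\qquad\|\nabla\phi\|_M\lesssim c_0.
\end{equation}
In any admissible norm, $\|f^y-f\|\leq|y|\|\nabla f\|$ and $\|f-P_{\leq j}f\|\lesssim2^{-j}\|\nabla f\|$. Also $|\ell-p|\leq|\ell-\phi|$. Hence, for $-4\leq j\leq\infty$,
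\begin{equation}\label{osc}
\|\phi_{\leq j}^y-p\|_M\lesssim\langle y\rangle c_0,\qquad\|\phi_{\leq j}^y-p\|_G\lesssim\langle y\rangle\eps.
\end{equation}

In the next two lemmas $\cA,\cB,\cC$ are admissible norms with $\|fg\|_\cC\lesssim\|f\|_\cA\|g\|_\cB$. For a large integer $K$ we put
\[
\omega_l=2^{-l}\|\nabla\phi_{\leq l+20}\|_\cA,\qquad E_j=\sum_{l\in\Z}\min\{1,2^{-K(j-l)}\}\,\omega_l\|\phi_l\|_\cB.
\]

\begin{lemma}[Paralinearization]\label{para}
Let $F\in C_c^\infty(\R^D)$, and let $P$ be $P_j$ or $2^{-j}\partial_aP_j$. Then $R_jF=PF(\phi)-F'(\phi_{\leq j})P\phi$ satisfies $\|R_jF\|_\cC\lesssim_KE_j$.
\end{lemma}

\begin{proof}
We use Meyer's telescoping formula \cite{Me},
\[
F(\phi)=F(Q)+\sum_lF_l\,\phi_l,\qquad F_l=\int_0^1F'(\phi_{\leq l-1}+s\phi_l)\,ds.
\]
By the chain rule, with one factor in $\cA$ and the others in $L^\infty$, we have $\|\nabla^KF_l\|_\cA\lesssim2^{Kl}\omega_l$. If $|l-j|>4$, then $P(F_l\phi_l)$ only involves $(1-P_{\leq i-4})F_l$, where $i=\max\{j,l\}$. The $\cA$ norm of this function is $\lesssim2^{-K(i-l)}\omega_l$.

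If $|l-j|\leq4$, then $P(F_l\phi_l)-F'(\phi_{\leq j})P\phi_l$ is the integral of $(F_l^y-F'(\phi_{\leq j}))\phi_l^y$ against the kernel of $P$. Here $\|F_l^y-F'(\phi_{\leq j})\|_\cA\lesssim(1+2^j|y|)\omega_l$. The lemma follows by summing over $l$.
\end{proof}

\begin{lemma}[Recovering $\phi_k$ from $v_k$]\label{recon}
We have $\|\T_{q^\pm}(\nabla\phi,\nabla\phi)\|_\cC\lesssim_K E_0$ and
\[
\|\rho_k\|_\cC\lesssim_KE_k+2^{-k}\|\nabla\e_k\|_\cA\|\phi_k\|_\cB.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{dec} and \eqref{ker}. Rescaling preserves admissibility, so in the second we may take $k=0$. By \eqref{vdef},
\[
\rho_0=(1-\Pi)\phi_0+\e[\e^*,\widetilde P_0]\phi_0-\e\widetilde P_0\Lambda .
\]
Since $\phi=\pi(\phi)$ and the range of $\pi'(\ell)$ is $T_p\M$, the first term equals $(1-\Pi)R_0\pi$. The second is bounded by $\|\nabla\e\|_\cA\|\phi_0\|_\cB$, and the third by $E_0$.
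\end{proof}

If $\cA=L^\infty$ then $\omega_l\lesssim c_l$. If $\cA=G$ then $\omega_l\lesssim2^{-l}$. Taking $(\cA,\cB,\cC)$ equal to $(G,S,L^2)$, $(L^\infty,S,S)$ and $(L^\infty,G,G)$ in Lemma \ref{para}, we get
\begin{equation}\label{moser}
\|R_jF\|_{L^2}\lesssim2^{-(\sigma+1)j}\Sn,\qquad\|P_jF(\phi)\|_S\lesssim2^{-\sigma j}\Sn,\qquad\|P_jF(\phi)\|_G\lesssim2^{-j}c_j.
\end{equation}

\begin{lemma}[Time derivatives]\label{time}
For any fixed Schwartz function $\KK$,
\begin{align}
\|(\KK*\partial_t\phi)^y-\J(p)(\KK*\Delta\phi)^y\|_{M^2}&\lesssim\langle y\rangle c_0^2,\label{t1}\\
\|\partial_t\phi_{\leq h}\|_G&\lesssim2^h\eps,\label{t2}\\
\|\nabla\partial_t\phi_j-\J(\phi_{\leq j})\nabla\Delta\phi_j\|_{L^2}&\lesssim2^{(2-\sigma)j}\Sn.\label{t3}
\end{align}
\end{lemma}

\begin{proof}
The function in \eqref{t1} is $\int\KK(y-z)[\J(\phi^z)-\J(p)]\Delta\phi^z\,dz$. After one integration by parts in $z$, it is dominated by
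\[
\int(|\KK|+|\nabla\KK|)(y-z)\,\big(|\phi^z-p|+|\nabla\phi^z|\big)|\nabla\phi^z|\,dz,
\]
and we apply \eqref{Mb} and \eqref{osc}.

For \eqref{t2} write $\partial_t\phi=\partial_a(\J(\phi)\partial_a\phi)+O(|\nabla\phi|^2)$. By \eqref{basic} the last term is $O(\eps^2)$ in $L^4_tL^{2d/3}_x$, and Bernstein's inequality applies.

For \eqref{t3} expand $\nabla\partial_t\phi_j=\sum_l\nabla P_j(\J(\phi)\Delta\phi_l)$ and consider three ranges. For $l<j-4$, only the pieces $P_i\J(\phi)$ with $|i-j|\leq2$ contribute. We put them in $S$ by \eqref{moser}, and use $\|\Delta\phi_{\leq j-5}\|_G\lesssim2^j$. For $|l-j|\leq4$, the difference from $\J(\phi_{\leq j})\nabla P_j\Delta\phi_l$ is the integral of $(\J(\phi^y)-\J(\phi_{\leq j}))\Delta\phi_l^y$ against the kernel of $\nabla P_j$. The first factor is $O(2^{-j}+|y|)$ in $G$, and the second is placed in $S$. For $l>j+4$, only $(1-P_{\leq l-4})\J(\phi)$ contributes, and its $G$ norm is $\lesssim2^{-l}c_l$. These last terms sum to
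\[
2^j\sum_{l>j}2^lc_la_l\lesssim2^{(2-\sigma)j}\Sn,
\]
by the Cauchy--Schwarz inequality, since $\sigma\geq1$.
\end{proof}

\begin{lemma}[Bounds on the frame]\label{gauge}
Write $c_h=c_{\lfloor h\rfloor}$. Then
\begin{equation}\label{g1}
\|\nabla\e_h\|_{L^\infty}\lesssim2^hc_h,\qquad\|\nabla\e_h\|_G+2^h\|\partial_h\e_h\|_G+\|\partial_t\e\|_G\lesssim\eps,
\end{equation}
and
\begin{equation}\label{g2}
\|\partial_a\e-\Gamma(p,\partial_a\ell)\e\|_{M^2}+\|\Delta\e-\Gamma(p,\Delta\ell)\e\|_{M^2}+\|\partial_t\e-\Gamma(p,\J\Delta\ell)\e\|_{M^2}\lesssim\eps^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{conn},
\[
|A_\mu(h)|\lesssim\int_{-\infty}^h|\partial_s\phi_{\leq s}|\,|\partial_\mu\phi_{\leq s}|\,ds.
\]
The function $\partial_s\phi_{\leq s}$ obeys the same bounds as $\phi_{\lfloor s\rfloor}$. Moreover $\|\nabla\phi_{\leq s}\|_{L^\infty}\lesssim2^sc_s$ and $\|\nabla\phi_{\leq s}\|_Y\lesssim2^{s/2}c_s$. Placing the two factors in $L^\infty\times L^\infty$, in $G\times L^\infty$ and in $Y\times Y$, we obtain
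\[
\|A_a(h)\|_{L^\infty}\lesssim2^hc_h^2,\qquad\|A_a(h)\|_G+\|A_a(h)\|_{M^2}\lesssim\sum_jc_j^2\lesssim\eps^2.
\]
Using \eqref{t2}, and placing the factors in $L^\infty\times G$ and in $Y\times G$, we obtain
\[
\|A_t(0)\|_G+\|A_t(0)\|_{M^2}\lesssim\eps\int_{-\infty}^02^{s/2}c_s\,ds\lesssim\eps^2.
\]
With \eqref{frame} and \eqref{conn}, this proves \eqref{g1}.

A spatial derivative of the integrand in \eqref{conn} costs a factor $O(2^s)$, whether it falls on one of the two factors above or on $p_s$, $\e_s$, $\pi'(\phi_{\leq s})$. Hence $\|\nabla A_a(0)\|_{M^2}\lesssim\eps^2$.

Since $\pi'(\ell)=\Pi+O(|\ell-p|)$, formula \eqref{conn} and the $L^\infty$ bounds show that the three functions in \eqref{g2} are dominated by
\[
|A_t(0)|+\sum_a\big(|A_a(0)|+|\nabla A_a(0)|\big)+|\nabla\ell|^2+|\ell-p|\big(|\nabla\ell|+|\Delta\ell|\big)+|\partial_t\ell-\J\Delta\ell|.
\]
Each term is $O(\eps^2)$ in $M^2$, by the above together with \eqref{Mb}, \eqref{osc} and \eqref{t1}.
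\end{proof}

We now combine \eqref{g1} with Lemma \ref{recon}, taking $(\cA,\cB,\cC)$ equal to $(L^\infty,X_0,X_0)$, $(G,S,L^2)$ and $(G,Y,M^2)$. In the first case we use $\|\phi_l\|_{X_0}\leq\max\{2^{-l/2},2^{l(d-1)/2}\}a_l$ and $\sigma\geq d/2$. The result is
\begin{gather}
\|\rho_0\|_{X_0}\lesssim c_0\Sn,\qquad\|\rho_k\|_{L^2}\lesssim2^{-(\sigma+1)k}\Sn,\qquad\|\rho_k\|_{M^2}\lesssim2^{-3k/2}c_k,\label{rho}\\
\|\T_{q^\pm}(\nabla\phi,\nabla\phi)\|_{X_0}\lesssim c_0\Sn,\qquad\|\T_{q^\pm}(\nabla\phi,\nabla\phi)\|_{L^2}\lesssim\Sn.\label{Tq}
\end{gather}

\section{Perturbative analysis of the Schr\"odinger equation}\label{pert}

Here we prove Proposition \ref{boot}. By scaling it suffices to treat $k=0$. We write $F\equiv F'$ if
\[
\|F-F'\|_{N_0}\leq C\eps^2a_0+C_\sigma c_0\Sn,
\]
with $C$ independent of $\sigma$. This relation is preserved under multiplication by bounded functions. The first lemma moves coefficients out of a bilinear operator.

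\begin{lemma}[Freezing coefficients]\label{freeze}
Let $F\in C_c^\infty(\R^D)$, and let $(U,W,H,r)$ be either
\[
(\nabla[F(\phi)],\ \nabla\phi,\ F',\ 0)\qquad\text{or}\qquad(\nabla\partial_t\phi,\ \nabla\Delta\phi,\ \J,\ 2).
\]
If $m$ has order $-r$, then
\[
\T_m(U,\nabla\phi)\equiv(H(p)\otimes1)\T_m(W,\nabla\phi),\qquad\T_m(\nabla\phi,U)\equiv(1\otimes H(p))\T_m(\nabla\phi,W).
\]
\end{lemma}

\begin{proof}
We use \eqref{dec} and \eqref{ker}; the two slots are treated alike. At low frequencies,
\[
\|P_{\leq-5}U^y-H(p)P_{\leq-5}W^y\|_{M^2}\lesssim\langle y\rangle c_0^2.
\]
For $r=2$ this is \eqref{t1}. For $r=0$ the function is an average of $(F'(\phi^z)-F'(p))\nabla\phi^z$, and we use \eqref{Mb} and \eqref{osc}. The other input is $\nabla\phi_j$ with $|j|\leq4$, whose $X_0$ norm is $\lesssim\Sn$. So these terms are acceptable.

For $j\geq-4$ we write
\[
P_jU^y-H(p)P_jW^y=\big(P_jU-H(\phi_{\leq j})P_jW\big)^y+\big(H(\phi^y_{\leq j})-H(p)\big)P_jW^y .
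\]
By \eqref{moser}, \eqref{t3} and \eqref{osc}, its $L^2$ norm is $\lesssim\langle y\rangle2^{(r+1-\sigma)j}\Sn$. By \eqref{Mb}, the other input has $M$ norm $\lesssim2^{-j/2}c_j$. The kernel contributes $2^{-rj}$. The total in $N_0$ is therefore
\[
\lesssim\sum_{j\geq-4}2^{(1/2-\sigma)j}c_j\Sn\lesssim c_0\Sn.\qedhere
\]
\end{proof}

\begin{lemma}\label{first}
We have $L(\e^*\phi_0)\equiv\QQ$.
\end{lemma}

\begin{proof}
Since $i\e^*=\e^*\J(p)$,
\begin{equation}\label{leib}
L(\e^*\phi_0)=\e^*\big(\partial_t\phi_0-\J(p)\Delta\phi_0\big)+(\partial_t\e)^*\phi_0-2i(\partial_a\e)^*\partial_a\phi_0-i(\Delta\e)^*\phi_0.
\end{equation}
By \eqref{eq} and \eqref{comm},
\[
\partial_t\phi_0-\J(p)\Delta\phi_0=\big(P_{\leq0}\J(\phi)-\J(p)\big)\Delta\phi_0+\T_\kappa(\nabla[\J(\phi)],\nabla\phi),
\]
where in the last term the matrix in the first slot is applied to the vector in the second.

Let $\KK$ be the kernel of $P_{\leq0}$. Then $\int\KK(y)(\phi^y-\ell)\,dy=0$ and $\J(\ell)=\J(p)$. Taylor's formula gives
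\[
|P_{\leq0}\J(\phi)-\J(p)|\lesssim\int|\KK(y)|\,|\phi^y-\ell|^2\,dy,
\]
which is $O(\eps^2)$ in $M^2$. To the term $\T_\kappa$ we apply Lemma \ref{freeze} twice: in the first slot with $F=\J$, and then in the second slot with $F=\pi$. By \eqref{ids}, the first term on the right of \eqref{leib} is $\equiv B\,\T_\kappa(\nabla\phi,\nabla\phi)$.

In the other three terms we substitute \eqref{g2}, at a cost of $C\eps^2a_0$. By \eqref{moser} with $F=\pi$,
\[
\|(1-\Pi)\phi_0\|_{L^2}+\|(1-\Pi)\nabla\phi_0\|_{L^2}\lesssim\Sn,
\]
while $\nabla\ell$ and $\Delta\ell$ are $O(c_0)$ in $M$. So we may replace $\phi_0$ and $\nabla\phi_0$ by their tangential parts. By \eqref{ids}, the sum of the three terms is then
\[
\equiv-\tfrac i2B(\J\Delta\ell,\phi_0)-B(\partial_a\ell,\partial_a\phi_0)-\tfrac12B(\Delta\ell,\phi_0)=-B(\partial_a\ell,\partial_a\phi_0)-B_-(\Delta\ell,\phi_0).
\]
Comparing with \eqref{quad} completes the proof.
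\end{proof}

\begin{lemma}\label{second}
We have $L\Lambda\equiv-\QQ+\QQ_{\rm res}$.
\end{lemma}

\begin{proof}
The coefficients $B_\pm$ are smooth functions of $(p,\e)$. By Lemma \ref{gauge} and \eqref{t1},
\[
|\partial_tB_\pm|+|\nabla B_\pm|+|\Delta B_\pm|\lesssim|\nabla\ell|+|\Delta\ell|+\alpha,\qquad\|\alpha\|_{M^2}\lesssim1.
\]
The function $\T_{q^\pm}(\nabla\phi,\nabla\phi)$ has bounded Fourier support, so its gradient also satisfies \eqref{Tq}. Hence all terms of $L\Lambda$ in which a derivative falls on $B_\pm$ are $O(c_0\Sn)$ in $N_0$.

For the remaining terms, Lemma \ref{freeze} with $r=2$ and \eqref{types} give
\begin{align*}
B_\pm L\T_{q^\pm}(\nabla\phi,\nabla\phi)&\equiv B_\pm\big[\pm i\T_{q^\pm}(\nabla\Delta\phi,\nabla\phi)-i\T_{q^\pm}(\nabla\phi,\nabla\Delta\phi)-i\Delta\T_{q^\pm}(\nabla\phi,\nabla\phi)\big]\\
&=B_\pm\T_{i\Omega_\pm q^\pm}(\nabla\phi,\nabla\phi).
\end{align*}
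Finally, $i\Omega_-q^-=-m^-$ and $i\Omega_+q^+=-\chi(32\xi)m^+$.
\end{proof}

If $\M$ is quasi-K\"ahler then $\QQ_{\rm res}=0$. The next lemma is the only step which requires $d\geq3$.

\begin{lemma}[The resonant term]\label{res}
If $d\geq3$, then $\|\widetilde P_0\QQ_{\rm res}\|_{\NN_0}\lesssim c_0\Sn$.
\end{lemma}

\begin{proof}
Regard $\QQ_{\rm res}$ as $B_+$ applied to a bilinear operator acting on $(\phi,\phi)$. The symbol of this operator has order $2$, is supported in $\{|\xi|\geq1/32\}$, and contains the factor $|\eta|^2$ when $|\eta|<1/2$. With $l_+=\max\{l,0\}$ and $\mu=\min\{1,2^l\}$, it follows that
\[
\QQ_{\rm res}=\sum_{l\in\Z}\ \sum_{|j-l_+|\leq10}\iint\KK_{jl}(y,z)B_+(\phi_j^y,\phi_l^z)\,dy\,dz,\qquad\iint|\KK_{jl}|(1+\mu|y|+\mu|z|)\lesssim2^{2l}.
\]
Below we omit a factor $1+\mu|y|+\mu|z|$, which the kernel absorbs. We make three substitutions in the term with indices $(j,l)$. Each has an error $O(2^{-|l|/2}c_l\Sn)$ in $N_0$, and these errors sum to $O(c_0\Sn)$.

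First we replace $\phi_j^y$ by $\e v_j^y$. For every $k$, \eqref{g1} gives
\[
\phi_k^y-\e v_k^y=\rho_k^y+(\e_k^y-\e)v_k^y,\qquad\|\e_k^y-\e\|_G\lesssim1+2^{-k}+|y|.
\]
Thus, by \eqref{rho} and \eqref{basic},
\begin{equation}\label{sub}
\|\phi_j^y-\e v_j^y\|_{L^2}\lesssim\mu^{-1}2^{-\sigma l_+}\Sn,\qquad\|\phi_l\|_M+\|v_l\|_M\lesssim\mu^{1/2}2^{-l}c_l.
\end{equation}
The error is $\lesssim2^l\mu^{-1/2}2^{-\sigma l_+}c_l\Sn$. This is as claimed, since $\sigma\geq3/2$.

Next we replace $\phi_l^z$ by $\e v_l^z$. For $l\geq0$ the argument is the same, with $j$ and $l$ exchanged. For $l<0$ we use $\|\phi_l^z-\e v_l^z\|_{M^2}\lesssim2^{-3l/2}c_l$ and $\|v_j\|_{X_0}\lesssim\Sn$.

By \eqref{types}, $B_+(\e\,\cdot,\e\,\cdot)$ is complex-linear in its first argument and antilinear in its second. So, in components, we are left with expressions $b\,v_j^y\,\overline{v_l^z}$, where $b$ is a smooth function of $(p,\e)$. By \eqref{t2} and \eqref{g1},
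\[
\|b\|_{L^\infty}+\|\nabla b\|_G+\|\partial_tb\|_G\lesssim1\qquad\text{on }[0,T].
\]
Continue $b$ so that it is independent of $t$ for $t\leq0$ and for $t\geq T$. Let $b_l$ be its mollification in $x$ and in $t$ at frequencies at most $\vartheta\mu$. Then $\|1_{[0,T]}(b-b_l)\|_G\lesssim\mu^{-1}$. Hence $(b-b_l)v_j^y$ obeys the first bound in \eqref{sub}, and our third substitution replaces $b$ by $b_l$.

We estimate what remains in $V'$. For $\|w\|_V\leq1$ we have to bound
\[
2^{2l}\Big|\iint b_l\,v_j^y\,\overline{v_l^z}\;\overline{1_{[0,T)}\widetilde P_0w}\,dx\,dt\Big|.
\]
Rescale so that the frequency $\mu$ becomes $1$, and apply Proposition \ref{trilin} with $\lambda=2^{|l|}$. By \eqref{vk}, the bound is
\[
2^{2l}\mu^{(d-4)/2}2^{-\delta_0|l|}a_ja_l.
\]
This is $\lesssim2^{\delta_0l}c_l\Sn$ for $l<0$. For $l\geq0$ it is $\lesssim2^{-l}c_l\Sn$, because $\sigma+d/2\geq3$. The sum over $j$ and $l$ is $O(c_0\Sn)$.
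\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
By \eqref{vdef} and Lemmas \ref{first}--\ref{res},
\[
\|Lv_0\|_{\NN_0}\leq C\eps^2a_0+C_\sigma c_0\Sn .
\]
Since $\phi_0=\e v_0+\rho_0$, the bound \eqref{rho} gives
\[
\|v_0(0)\|_{L^2}\leq\|P_0\phin\|_{L^2}+C_\sigma c_0\Sn,\qquad\|\phi_0\|_{X_0}\leq\|v_0\|_{X_0}+C_\sigma c_0\Sn.
\]
With Proposition \ref{lin} we conclude that $a_0\leq C\|P_0\phin\|_{L^2}+C\eps^2a_0+C_\sigma c_0\Sn$. The constant $C$ does not depend on $\sigma$, so a single choice of $\eps$ absorbs the middle term for all $\sigma$.
\end{proof}

\section{The main linear estimate}\label{linear}

We begin with a bilinear estimate of the type found in \cite{PV,IT}.

\begin{lemma}\label{bil}
Let $f\in\mathcal W_h$ and $v\in\mathcal W_k$, and assume that $\hat v=0$ for $|\xi|\leq2^{k-5}$. Then
\[
\|fv\|_{L^2_{t,x}}\lesssim2^{h(d-1)/2}2^{-k/2}[f][v].
\]
In particular $\|v\|_{X_k}\lesssim[v]$.
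\end{lemma}

\begin{proof}
The second claim follows from the first and the definitions of $Z$ and $Y$. For the first, rescale so that $h=0$, and put $\lambda=2^k$. If $\lambda\lesssim1$ we use $\|fv\|_{L^2}\leq\|f\|_G\|v\|_S$ and Bernstein's inequality.

Let $\lambda\gg1$. Convolution with an integrable kernel increases $[v]$ by at most a constant factor. So we may assume that $|\xi_1|\gtrsim\lambda$ on the support of $\hat v$. Set
\[
\varrho(t,s)=\int\langle s-y_1\rangle^{-2}|f(t,y)|^2\,dy,\qquad\theta(t,s)=\int_{-\infty}^s\varrho(t,s')\,ds',
\]
and regard both as functions of $(t,x_1)$. Then $\theta\lesssim[f]^2$, $|\partial_1^2\varrho|\lesssim\varrho$, and $\varrho^y\lesssim\langle y\rangle^2\varrho$.

Since $f$ has bounded Fourier support, we have $|f|^2\lesssim\varrho$ and $\int\langle s-y_1\rangle^{-2}|\nabla f|^2dy\lesssim\varrho$. The identity
\[
\partial_t|f|^2=-2\operatorname{div}\operatorname{Im}(\bar f\nabla f)+2\operatorname{Re}(\bar fLf)
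\]
then gives $|\partial_t\theta|\lesssim\varrho+\beta(t)$, where $\beta(t)=\int|f||Lf|\,dx$ and $\|\beta\|_{L^1}\leq[f]^2$.

We can write $v=\KK*\partial_1v$ with $\int|\KK|\langle y\rangle\,dy\lesssim\lambda^{-1}$. Hence
\begin{equation}\label{ell}
\int\varrho|v|^2\,dx\lesssim\lambda^{-2}\int\varrho|\partial_1v|^2\,dx.
\end{equation}
The function $I(t)=\int\theta\operatorname{Im}(\bar v\partial_1v)\,dx$ is $O(\lambda[f]^2[v]^2)$, and
\[
I'=2\int\varrho|\partial_1v|^2-\frac12\int\partial_1^2\varrho\,|v|^2+\int\partial_t\theta\operatorname{Im}(\bar v\partial_1v)+\int\theta\operatorname{Im}\big(\overline{Lv}\,\partial_1v+\bar v\,\partial_1Lv\big).
\]
By \eqref{ell}, the first term absorbs the second, and also the part of the third which comes from $\varrho$. The part which comes from $\beta$ has time integral $O(\lambda[f]^2[v]^2)$. So does the last term, because $\partial_1$ acts on $v$ and $Lv$ by convolution with a kernel of $L^1$ norm $O(\lambda)$. Therefore $\iint\varrho|\partial_1v|^2\lesssim\lambda[f]^2[v]^2$. The lemma follows from \eqref{ell} and $|f|^2\lesssim\varrho$.
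\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
We take $k=0$. Smooth projections onto annuli are bounded on all our spaces. So every function introduced below may be assumed to have Fourier support in $\{2^{-5}\leq|\xi|\leq2^5\}$.

Lemma \ref{bil} and the Strichartz estimates give $\|e^{it\Delta}f\|_{X_0}\lesssim\|f\|_{L^2}$. The norms $S$, $Z$ and $Y$ satisfy $\|(\sum|g_j|^2)^{1/2}\|^2\lesssim\sum\|g_j\|^2$. Hence atoms are bounded in $X_0$. By (V1), this settles the $V'$ part of the source.

It remains to bound $v$ by $R=\|v(0)\|_{L^2}+\|F\|_{N_0}$, where $F=Lv$. Let $g\in L^1_tL^2_x$ be supported in a compact interval of positive times, with norm at most one in $L^1_tL^2_x$ or in $L^{4/3}_tL^{2d/(d+1)}_x$. Let $w$ solve $Lw=-g$ and vanish for large $t$. The Strichartz estimates give $[w]\lesssim1$, so $\|w\|_{X_0}\lesssim1$. Therefore
\[
\Big|\iint v\bar g\Big|=\Big|\int v(0)\overline{w(0)}\,dx+\iint_{t>0}F\bar w\Big|\lesssim R.
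\]
Negative times are handled in the same way, so $\|v\|_S\lesssim R$. Consequently
\[
[v]^2\leq\|v\|_S^2+\|v\|_{X_0}\|F\|_{N_0}\lesssim R^2+[v]R.
\]
As $[v]$ is finite, we get $\|v\|_{X_0}\lesssim[v]\lesssim R$.

Finally, for disjoint intervals $I_j$, the quantity $(\sum_j\|\int_{I_j}e^{-it\Delta}F\,dt\|_{L^2}^2)^{1/2}$ is the pairing of $F$ with an atom. It is thus $\lesssim\|F\|_{N_0}$, which proves $\|v\|_V\lesssim R$.
\end{proof}

\section{The trilinear estimate}\label{tri}

We first treat free waves whose frequencies are not collinear.

\begin{lemma}\label{free}
Let $d\geq3$ and $\lambda\geq1$. Let $\tau_1,\tau_2,\tau_3\subset\{|\xi|\lesssim\lambda\}$ be cubes of a fixed small side length. Assume that every triangle with vertices in the enlarged cubes $4\tau_1,4\tau_2,4\tau_3$ has two sides $\approx\lambda$, one side $\approx1$, and area $\gtrsim\lambda$. Let $u_i=e^{it\Delta}f_i$, where $\|f_i\|_{L^2}\leq1$ and $\hat f_i$ is supported in $\tau_i$. Then
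\begin{equation}\label{freeb}
\|u_1u_2u_3\|_{L^{p}_{t,x}}\lesssim\lambda^C,\qquad\|u_1u_2u_3\|_{L^1_{t,x}}\lesssim\lambda^{-2\delta_0},
\end{equation}
for some $p<1$ and $C,\delta_0>0$ which depend only on $d$.
\end{lemma}

\begin{proof}
\emph{Step 1: reductions.} Suppose that $\tau_i$ and $\tau_j$ are at distance $\nu$. After a Galilean transformation and a rescaling, Tao's bilinear restriction theorem \cite{Ta2} states that
\begin{equation}\label{tao}
\|u_iu_j\|_{L^r}\lesssim_r\nu^{d-(d+2)/r},\qquad r>\tfrac{d+3}{d+1}.
\end{equation}
The power of $\nu$ is negative for $r<(d+2)/d$, and $\|u_i\|_{L^\infty}\lesssim1$. So there is $\delta_1>0$ such that $\|u_iu_j\|_{L^r}\lesssim_r\nu^{-\delta_1}$ for all $r\in(3/2,2]$. For these $r$,
\[
\|u_1u_2u_3\|_{L^{2r/3}}\leq\prod_{i<j}\|u_iu_j\|_{L^r}^{1/2}\lesssim_r\lambda^{-\delta_1}.
\]
By H\"older's inequality, with $r$ close to $3/2$, the first bound in \eqref{freeb} implies the second.

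If $d\geq4$, then \eqref{tao} holds for some $r<3/2$, and the first bound follows. So let $d=3$. Powers of $\lambda$ are now harmless. We rescale so that the frequencies lie in the unit ball, and normalize the data again. We claim that
\begin{equation}\label{level}
|\mathcal E|\lesssim\lambda^C\alpha^{-3+1/30},\qquad\text{where }\mathcal E=\{\min_i|u_i|>\alpha\},\quad0<\alpha\lesssim1.
\end{equation}
This bounds $\min_i|u_i|$ in $L^{3-1/40}$. Since $|u_1u_2u_3|=\min_i|u_i|\cdot\max_{i<j}|u_iu_j|$, it gives the first bound in \eqref{freeb} when combined with \eqref{tao} for $r$ close to $3/2$.

To prove \eqref{level}, fix a small $\eta>0$. If $\alpha^{-\eta}\lesssim_\eta\lambda$, the $L^{10/3}$ Strichartz estimate suffices. Otherwise we write $A\lessapprox A'$ for $A\lesssim_\eta\alpha^{-C\eta}A'$, so that $\lambda\lessapprox1$.

\emph{Step 2: localization.} Fix $i$. Let $0\leq\psi\leq1$ be a bump function which equals $1$ on $\tau_i$ and is supported in $2\tau_i$. Let $Ef=e^{it\Delta}\psi(D)f$. The kernel of $EE^*$ is $O(\lambda^C\langle(t,x)\rangle^{-3/2})$.

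Tile $\R^4$ by cubes $U$ of side $R$, and split the tiling into $16$ families of $R$-separated cubes. Let $f_U$ be the element of least norm in the convex set
\[
\{g\in L^2:\ |u_i-Eg|\leq\alpha/2\text{ on }U\}.
\]
The constraint is strict at $g=f_i$. The Lagrange multiplier rule therefore provides a complex measure $\nu_U$ on $\overline U$ such that
\[
f_U=E^*\nu_U,\qquad\operatorname{Re}\langle f_i-f_U,E^*\nu_U\rangle=\tfrac\alpha2\|\nu_U\|.
\]
Summing over finitely many cubes of one family, we get
\[
\sum\|f_U\|^2+\frac\alpha2\sum\|\nu_U\|\leq\Big\|\sum f_U\Big\|\leq\Big(\sum\|f_U\|^2\Big)^{1/2}+C\lambda^CR^{-3/4}\sum\|\nu_U\|.
\]
Choose $R$ so that $C\lambda^CR^{-3/4}=\alpha/2$. Then $\alpha^{-4/3}\leq R\lessapprox\alpha^{-4/3}$, and $\sum\|f_U\|^2\leq1$ for each family.

Doing this for $i=1,2,3$, we obtain free waves $u_{i,U}$, with frequencies in $2\tau_i$ and $L^2_x$ norms at most $\beta_U$, such that
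\[
\sum_U\beta_U^2\lesssim1,\qquad|u_{i,U}|\geq\alpha/2\quad\text{on }\mathcal E\cap U.
\]

\emph{Step 3: the estimate on one cube.} On $U$, take the standard wave packet decomposition of $u_{i,U}$. The packets are adapted to tubes $\mathsf T$ of length $R$ and width $R^{1/2+\eta'}$, where $\eta'\ll\eta$. Their $L^2_x$ norms satisfy $\sum w_{i,\mathsf T}^2\lesssim\beta_U^2$. We discard the tails of the packets and the packets with $w_{i,\mathsf T}\leq R^{-100}$. This changes $u_{i,U}$ on $U$ by less than $\alpha/4$.

Divide $U$ into cubes $q$ of side $R^{1/2}$, and put
\[
m_i(q)=\sum_{\mathsf T\cap q\neq\emptyset}w_{i,\mathsf T}^2,\qquad m=\alpha^{4/7}.
\]
We call $q$ \emph{heavy} if $m_i(q)>m$ for all three $i$, and \emph{light} otherwise.

On light cubes we use the refined Strichartz estimate of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2, Corollary 4.3]{GIOW}. Consider a sum of $W$ packets with norms comparable to $w$, and a union of cubes $q$ each of which meets at most $N$ of the tubes. The estimate states that the $L^{10/3}$ norm of the sum on this union is
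\[
\lessapprox(N/W)^{1/5}W^{1/2}w=(Nw^2)^{1/5}(Ww^2)^{3/10}.
\]
We apply it to the $O(\log R)$ dyadic values of $w$, on the cubes where $m_i(q)\leq m$. The part of $\mathcal E\cap U$ in light cubes thus has measure
\[
\lessapprox\alpha^{-10/3}m^{2/3}\beta_U^2=\alpha^{-62/21}\beta_U^2.
\]

On heavy cubes we use the multilinear Kakeya inequality for three families of tubes in $\R^4$ \cite[Theorem 1]{CV}. For tubes of unit width, with directions $e(\mathsf T)$ and weights $b_{\mathsf T}\geq0$, it states that
\[
\int\Big(\sum_{\mathsf T_1,\mathsf T_2,\mathsf T_3}|e(\mathsf T_1)\wedge e(\mathsf T_2)\wedge e(\mathsf T_3)|\prod_{i=1}^3b_{\mathsf T_i}1_{\mathsf T_i}\Big)^{1/2}\lesssim\prod_{i=1}^3\Big(\sum_{\mathsf T_i}b_{\mathsf T_i}\Big)^{1/2}.
\]
By the assumption on areas, the wedge products in our case are $\gtrsim\lambda^{-1}$. Hence $\sum_q\prod_im_i(q)^{1/2}\lessapprox\beta_U^3$. Almost orthogonality of the packets gives $\alpha^2|\mathcal E\cap q|\lesssim R^{1/2}\min_im_i(q)$. On a heavy cube, $\min_im_i(q)\leq m^{-1/2}\prod_im_i(q)^{1/2}$. So the part of $\mathcal E\cap U$ in heavy cubes has measure
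\[
\lessapprox\alpha^{-2}R^{1/2}m^{-1/2}\beta_U^3\lessapprox\alpha^{-62/21}\beta_U^2.
\]
We sum over $U$. Since $62/21=3-1/21$, this proves \eqref{level} if $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trilin}]
Normalize the four norms to be one. We may assume $\delta_0\leq1/2$. Using (V3), split each of $f,g,w$ into a part where $|\tau+|\xi|^2|\leq\vartheta\lambda$ and a remainder which is $O(\lambda^{-1/2})$ in $L^2$.

Terms which contain a remainder are $O(\lambda^{-1/2})$. If the remainder is that of $f$ or $w$, we place it in $L^2$, we place $g$ in $G$, and we place the third function in $S$. If it is that of $g$, we place it in $L^2_tL^d_x$ by Bernstein's inequality, and the other two functions in $S$.

In the remaining term, decompose the three functions into frequency cubes $\tau_1,\tau_2,\tau_3$ of side $\vartheta$. A triple contributes only if it contains frequencies with
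\[
\xi_1=\xi_2+\xi_3+O(\vartheta),\qquad|\xi_1|^2=|\xi_2|^2+|\xi_3|^2+O(\vartheta\lambda),\qquad|\xi_2|\approx1,\quad|\xi_3|\approx\lambda.
\]
Then $\xi_2\cdot\xi_3=O(\vartheta\lambda)$. So the sides $\xi_1-\xi_2$ and $\xi_1-\xi_3$ are almost perpendicular, with lengths $\approx\lambda$ and $\approx1$. For small $\vartheta$, Lemma \ref{free} applies to each such triple. There are $O(1)$ choices of $\tau_2$, and the cubes $\tau_1,\tau_3$ determine each other up to $O(1)$ choices. It suffices to bound
\[
\Theta(f,g,w)=\sum_{\tau_1,\tau_2,\tau_3}\|P_{\tau_1}f\cdot P_{\tau_2}g\cdot P_{\tau_3}w\|_{L^1},
\]
where the sum runs over these triples.

An atom is dominated pointwise by the square function of its free waves. By Khintchine's inequality, with independent signs for the three factors, both bounds in \eqref{freeb} therefore extend to atoms. The $L^2$ norms of the data are then replaced by their $\ell^2$ sums over the intervals of the atom.

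Now decompose $f,g,w$ as in (V2). The $L^1$ bound and the Cauchy--Schwarz inequality in $(\tau_1,\tau_3)$ give
\[
\Theta(f^{(N_1)},g^{(N_2)},w^{(N_3)})\lesssim\lambda^{-2\delta_0}.
\]
On the other hand, $\|F\|_{L^1}\leq\|F\|_{L^p}^p\|F\|_{L^\infty}^{1-p}$. So the $L^p$ bound and Bernstein's inequality give
\[
\Theta(f^{(N_1)},g^{(N_2)},w^{(N_3)})\lesssim\lambda^C2^{-(1-p)(N_1+N_2+N_3)}.
\]
Summing the smaller of the two bounds, we obtain $\Theta(f,g,w)\lesssim\lambda^{-2\delta_0}\log^3(2\lambda)\lesssim\lambda^{-\delta_0}$.
\end{proof}

\section{Proof of Proposition \ref{lwp}}\label{local}

The theorem of \cite{Ch} is stated for closed domains, so we give a proof on $\R^d$. As in the work of Sulem, Sulem and Bardos on the sphere \cite{SSB}, we avoid the loss of derivatives by differentiating the equation in time.

For $0<\nu\leq1$, consider the strongly parabolic system
\[
\partial_t\phi=(\nu+\J(\phi))\Delta\phi-\nu\pi''(\phi)(\partial_a\phi,\partial_a\phi).
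\]
It has a local solution in $Q+H^\infty$, which continues as long as a fixed high Sobolev norm is bounded \cite[Chapter 15]{Tay}. Near $\M$, the normal vector $\mathbf n=\phi-\pi(\phi)$ satisfies
\[
(\partial_t-\nu\Delta)\mathbf n=(1-\pi'(\phi))\J(\phi)\Delta\phi+\nu\pi'(\phi)\pi''(\phi)(\partial_a\phi,\partial_a\phi).
\]
The right-hand side is tangent at $\pi(\phi)$, hence orthogonal to $\mathbf n$. So $\|\mathbf n\|_{L^2}$ does not increase, and $\phi$ takes values in $\M$. The system then reads
\[
\partial_t\phi=\J_\nu(\phi)\Delta\phi,\qquad\J_\nu=\nu\Pi+\J .
\]
We prove estimates for this equation which are uniform in $0\leq\nu\leq1$. Since $\J_\nu\vX\cdot\vX\geq0$, the norm $\|\nabla\phi\|_{L^2}$ does not increase.

Assume that $\|\nabla\phi\|_{W^{1,\infty}}\leq K$. For $m\geq1$ let $y=\partial_t^m\phi$. Then
\[
\partial_ty=\J_\nu\Delta y+F,\qquad F=\sum_{j=1}^m\binom mj\partial_t^j[\J_\nu(\phi)]\,\Delta\partial_t^{m-j}\phi,
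\]
and therefore $\frac d{dt}\|\nabla y\|_{L^2}^2\leq2\|\nabla y\|_{L^2}\|\nabla F\|_{L^2}$.

Use the equation to eliminate the time derivatives in $F$. Then $\nabla F$ is a sum of products of at least two derivatives of $\phi$, with bounded coefficients. The total order of each product is $2m+3$, and each factor has order at most $2m+1$. If there are exactly two factors, both have order at least $2$. The Gagliardo--Nirenberg inequalities thus give $\|\nabla F\|_{L^2}\lesssim_{K,m}\|\nabla\phi\|_{H^{2m}}$.

Similarly, $\nabla y-\J_\nu^m\nabla\Delta^m\phi$ and $(1-\Pi(\phi))\nabla\Delta^m\phi$ are sums of products of at least two derivatives, of total order $2m+1$. Their $L^2$ norms are $\lesssim_{K,m}\|\nabla\phi\|_{H^{2m-1}}$. Since $|\J_\nu^m\vX|\geq|\Pi\vX|$, interpolation gives
\[
\|\nabla\phi\|_{H^{2m}}\approx_{K,m}\|\nabla y\|_{L^2}+\|\nabla\phi\|_{L^2}.
\]
Also $\frac d{dt}\|\phi-Q\|_{L^2}\lesssim\|\Delta\phi\|_{L^2}$. By Gronwall's inequality, every Sobolev norm of $\phi-Q$ is bounded on bounded time intervals, in terms of $K$ and the data only. For $\nu=0$ this yields the continuation criterion, once local existence is known.

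To obtain local existence, take $K=\|\nabla\phin\|_{W^{1,\infty}}+1$. The bounds above control $\|\partial_t\phi\|_{W^{2,\infty}}$. So the assumption $\|\nabla\phi\|_{W^{1,\infty}}\leq K$ persists for a time which is independent of $\nu$ and depends only on a fixed Sobolev norm of the data. A subsequential limit as $\nu\to0$ is a smooth solution of \eqref{eq}.

For uniqueness we argue as in \cite{Ch}. The difference $w=\phi-\phi'$ of two smooth solutions satisfies
\[
\partial_tw=\J(\phi)\Delta w+(\J(\phi)-\J(\phi'))\Delta\phi'.
\]
Pair this with $w-\Delta w$. The term $\J(\phi)\Delta w\cdot\Delta w$ vanishes, and the other terms are $O(\|w\|_{H^1}^2)$ after an integration by parts. Hence $w=0$. \qed

\end{document}
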